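\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\HN}{HN}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\title{The subspace theorem for manifolds\\ and unstable Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Breuillard and de Saxcé asked whether their subspace theorem for submanifolds of $\GL_d(\R)$ holds as soon as the Schubert closure of the manifold is defined over $\QQ$. We prove that it does, and that only the unstable Schubert varieties need to be taken into account. We also show that $d!$ exceptional subspaces always suffice, and that $(d!)^{1-o(1)}$ are sometimes needed.
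\end{abstract}

\section*{Introduction}

Schmidt's subspace theorem \cite{schmidt} and the theorem of Kleinbock and Margulis on extremal manifolds \cite{km} both say that a diophantine inequality has few solutions, unless some linear subspace forces it to have many. The first concerns algebraic points, the second almost every point of a manifold. Breuillard and de Saxcé \cite{bs} found a common generalization. It applies to analytic submanifolds of $\GL_d(\R)$ whose Zariski closure, or more generally whose Pl\"ucker closure, is defined over $\QQ$. Their exceptional subspaces depend only on the Schubert varieties containing the manifold, and they asked \cite[\S1.8]{bs} whether it is enough that the intersection of these varieties be defined over $\QQ$. In this paper we answer the question positively, in a stronger form.

\bigskip

Let $d\geq2$. Throughout, a \emph{manifold} is the image $M=\phi(U)$ of a connected open subset $U$ of a Euclidean space under an analytic map $\phi:U\to\GL_d(\R)$, possibly constant. ``Almost every'' refers to Lebesgue measure on $U$. Let $L_1,\dots,L_d$ denote the rows of a matrix $L$. For $J\subset\{1,\dots,d\}$ and a subspace $W\leq\R^d$, let $\rho_L(J,W)$ be the rank of the family $(L_i|_W)_{i\in J}$. The \emph{Schubert closure} $\Sch(M)$ is the intersection of all the sets
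\begin{equation}\label{schubert}
\{L\in\GL_d(\R)\ ;\ \rho_L(J_j,W)\leq r_j \text{ for } j=1,\dots,m\},\qquad J_1\subset\dots\subset J_m,
\end{equation}
that contain $M$. This agrees with \cite{bs}, since translates of Schubert varieties are cut out by such rank conditions. We call \eqref{schubert} \emph{unstable} if $r_j<|J_j|\dim W/d$ for some $j$. Let $\Sch^u(M)$ be the intersection of the unstable sets \eqref{schubert} containing $M$, or $\GL_d(\R)$ if there are none. It is \emph{defined over $\QQ$} if it is the zero set in $\GL_d(\R)$ of polynomials with algebraic coefficients.

\begin{theorem}[Subspace theorem]\label{main}
Let $M$ be a manifold such that $\Sch^u(M)$ is defined over $\QQ$. This is the case in particular if $\Sch(M)$ is defined over $\QQ$. Then there is a union $\mathcal V$ of at most $d!$ proper subspaces of $\Q^d$ with the following property. For almost every $L\in M$ and every $\eps>0$, only finitely many $\bx\in\Z^d\setminus\mathcal V$ satisfy
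\begin{equation}\label{total}
|L_1(\bx)\cdots L_d(\bx)|\leq\|\bx\|^{-\eps}.
\end{equation}
\end{theorem}

Apart from the bound $d!$, the theorem was known in two situations. One is that of a Pl\"ucker closure defined over $\QQ$ \cite[Theorem~1 and \S1.8]{bs}. The other is that in which the real and rational Harder--Narasimhan filtrations coincide \cite[Proposition~2]{bs}, as happens if $\Sch(M)$ is defined over $\Q$ or if no unstable Schubert variety contains $M$. For the role of unstable Schubert varieties in criteria for extremality and equidistribution, see \cite{abrs,hdr,yang}. In \S\ref{curves} we give simple curves that satisfy our hypothesis and are in neither situation.

That the exceptional subspaces can be chosen independently of $\eps$ was first shown, for a single algebraic matrix, by Vojta \cite{vojta}. Schmidt \cite{refinement} bounded their number by $d^{2d^2}$. For manifolds, the bound proved in \cite{bs} is the ordered Bell number $b(2^d)$, and the bound $(2d)^d$ is announced there without proof. Our bound is close to optimal, even for a single matrix.

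\begin{theorem}[Many exceptional subspaces]\label{many}
There is an absolute constant $C$ such that for every large $d$ there exists $L\in\GL_d(\Q(\sqrt2,\sqrt3))$ with the following property. At least $d!/(C\log d)^d$ proper subspaces are needed to cover all but finitely many integer solutions to \eqref{total} with $\eps=1/d$.
\end{theorem}

The optimal number of subspaces is therefore $(d!)^{1-o(1)}$. We do not determine it exactly.

One might hope that Theorem~\ref{main} reflects a principle free of arithmetic assumptions, namely that a manifold always inherits its diophantine behavior from its Schubert closure. This closure was proposed as the natural candidate for such a principle in the introduction of \cite{abrs}. The principle is false.

\begin{theorem}[No inheritance from the Schubert closure]\label{noinherit}
There are manifolds $M\subset M'$ in $\GL_8(\R)$ with $\Sch(M)=\Sch(M')$ such that:
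\begin{itemize}
\item for almost every $L\in M'$ and every $\eps>0$, inequality \eqref{total} has finitely many integer solutions;
\item for every $L\in M$, it has infinitely many with $\eps=1/4$.
\end{itemize}
\end{theorem}

The proof in \cite{bs} applies Schmidt's theorem at one algebraic point of the closure of $M$ and transfers the conclusion to $M$ by inheritance. In view of Theorem~\ref{noinherit} we must proceed differently. We apply Schmidt's theorem to a sequence of auxiliary weighted flags, obtained by taking Harder--Narasimhan filtrations alternately over $\R$ and over $\Q$. These flags are algebraic because each of their members is either rational or canonically singled out among the unstable subspaces. Each application gives a lower bound for covolumes along $M$, with an error term. The errors telescope, and the first $n$ of them add up to $O(\sqrt n)$, so they disappear on average.

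The addition and scalar product of filtrations that we use are standard; see Cornut \cite{cornut} for their relation to Harder--Narasimhan theory. The averaging in \S\ref{comparison} is modeled on the inductive means of Sturm \cite{sturm}.

\bigskip

Section~\ref{sec-main} states and proves a parametric version of Theorem~\ref{main}, and then deduces the theorem from it. Section~\ref{sec-ex} contains the examples, including the proofs of Theorems~\ref{many} and~\ref{noinherit}.

\section{The main result}\label{sec-main}

\subsection{Dynamical formulation}

A \emph{flow} is a semigroup $a_t=\diag(e^{A_1t},\dots,e^{A_dt})$, $t\geq0$. It is \emph{unimodular} if $\sum A_i=0$. We identify a subspace of $\Q^d$ with its real span. If $W\leq\R^d$ is represented by the decomposable vector $\bw\in\wedge^k\R^d$, its \emph{expansion rates} are
\[
\tau_L(W)=\lim_{t\to\infty}\tfrac1t\log\|a_tL\bw\|,\qquad \tau_M(W)=\max_{L\in M}\tau_L(W),
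\]
with $\tau_L(0)=0$. They take finitely many values. By analyticity, for a given $W$ we have $\tau_L(W)=\tau_M(W)$ for almost every $L$. The function $\tau_M$ is submodular \cite[Lemma~1]{bs}:
\[
\tau_M(W+W')+\tau_M(W\cap W')\leq\tau_M(W)+\tau_M(W').
\]
It therefore has a Harder--Narasimhan filtration $0=V_0<\dots<V_h=\Q^d$, with slopes $s_1<\dots<s_h$ \cite[Proposition~1]{bs}. Among the rational subspaces minimizing $\tau_M-s_i\dim$, the smallest is $V_{i-1}$ and the largest is $V_i$. We write $\lambda_1\leq\dots\leq\lambda_d$ for the successive minima of a lattice.

\begin{theorem}[Parametric version]\label{param}
Suppose that $\Sch^u(M)$ is defined over $\QQ$, and let $(a_t)$ be a flow. For almost every $L\in M$ and each $i=1,\dots,h$,
\[
\lim_{t\to\infty}\tfrac1t\log\lambda_k(a_tL\Z^d)=s_i\qquad\text{if }\dim V_{i-1}<k\leq\dim V_i.
\]
Moreover, given $\eps>0$, for $t$ large enough every $\bx\in\Z^d$ with $\|a_tL\bx\|\leq e^{(s_i-\eps)t}$ belongs to $V_{i-1}$.
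\end{theorem}

The proof uses two known results. The first is a form of Schmidt's theorem that goes back to Faltings and W\"ustholz \cite{fw}; see also \cite{ef}.

\begin{known}[{\cite[Theorem~3]{bs}}]\label{point}
The conclusion of Theorem~\ref{param} holds when $M$ is a single matrix with algebraic entries.
\end{known}

The second is quantitative non-divergence, for analytic maps.

\begin{known}[{\cite[Theorem~2.2]{k08}, \cite[Proposition~2.1]{k10}}]\label{nondiv}
Every point of $U$ is the center of a ball $B$, with closure in $U$, for which there are $C,\alpha>0$ as follows. Let $g\in\GL_d(\R)$ and $0<\eta\leq\kappa\leq1$. Suppose that $\sup_{u\in B}\|g\phi(u)\bw\|\geq\kappa^k$ for all $k$ and all non-zero decomposable $\bw\in\wedge^k\Z^d$. Then
\[
|\{u\in B\ ;\ \lambda_1(g\phi(u)\Z^d)<\eta\}|\leq C(\eta/\kappa)^\alpha.
\]
\end{known}

\subsection{Expansion rates and unstable Schubert varieties}

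Put $\rho_M=\max_{L\in M}\rho_L$. Order the indices so that $A_1\geq\dots\geq A_d$, and write $[j]=\{1,\dots,j\}$. Then $\tau_L(W)$ is the sum of the $A_j$ over those $j$ at which $\rho_L([j],W)$ increases \cite[\S1.2]{bs}. Summing by parts, and using that finitely many maximal ranks are attained simultaneously, we get
\begin{equation}\label{ranks}
\tau_M(W)=\sum_{j<d}(A_j-A_{j+1})\rho_M([j],W)+A_d\dim W.
\end{equation}

We call a set of matrices or of subspaces \emph{definable} if it is semialgebraic with real algebraic coefficients. By the Tarski--Seidenberg theorem, a set described by a first order formula with real algebraic parameters is definable. If $\{W\}$ is definable, then $W$ has a basis with algebraic coordinates.

\begin{lemma}\label{definable}
Suppose that $M\subset X\subset\Sch^u(M)$ for some definable set $X$. Then $\Sch^u(M)$ is defined over $\QQ$. Moreover, for every unimodular flow and every $c<0$, the set $\{W\ ;\ \tau_M(W)\leq c\}$ is definable.
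\end{lemma}

\begin{proof}
The sets $M$ and $X$ lie in the same unstable sets \eqref{schubert}, so $\Sch^u(M)$ is definable. The space of polynomials of degree at most $d$ vanishing on it is then definable, and so has an algebraic basis. These polynomials cut out $\Sch^u(M)$.

For a unimodular flow, \eqref{ranks} becomes
\[
\tau_M(W)=\sum_{j<d}(A_j-A_{j+1})\Big(\rho_M([j],W)-\frac jd\dim W\Big).
\]
If this is negative, the conditions $\rho_L([j],W)\leq\rho_M([j],W)$, $j<d$, define an unstable set \eqref{schubert}. It contains $M$, hence $X$, and $\tau_L(W)\leq\tau_M(W)$ on it. So for $c<0$, we have $\tau_M(W)\leq c$ if and only if $\tau_L(W)\leq c$ for all $L\in X$. This says that certain Pl\"ucker coordinates of $LW$ vanish for all $L\in X$, which is a first order condition.
\end{proof}

Taking for $X$ the real points of the Zariski, Pl\"ucker or Schubert closure, we see that our hypothesis holds whenever one of these is defined over $\QQ$.

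\subsection{Filtrations}

A basis $(e_i)$ of $\R^d$ and real \emph{weights} $(x_i)$ define a \emph{filtration} $x$, namely the family of subspaces $x^s=\langle e_i\ ;\ x_i\geq s\rangle$, $s\in\R$. We call the $x^s$ the \emph{steps} of $x$, and say that the basis is \emph{adapted} to $x$. A filtration is \emph{rational}, or \emph{algebraic}, if its steps are. We write $x\leq y$ if $x^s\subset y^s$ for all $s$, and we let $x^+$ be the filtration with weights $\max(x_i,0)$.

Let $\bw=\sum_Iw_Ie_I$ represent a subspace $W$, and put $x_I=\sum_{i\in I}x_i$. Define
\[
\deg_x(W)=\min\{x_I\ ;\ w_I\neq0\},\qquad \|\bw\|_{x,t}=\max_I|w_I|e^{-tx_I}.
\]
In what follows, implied constants may depend on everything except $t\geq0$ and $\bw$. A change of adapted basis is block triangular, so it changes $\|\bw\|_{x,t}$ only by a bounded factor.

Any two filtrations $x,y$ have a common adapted basis. In such a basis, $x+y$ is the filtration with weights $x_i+y_i$, and
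\[
\langle x,y\rangle=\sum x_iy_i,\qquad |x|^2=\langle x,x\rangle,\qquad \operatorname{dist}(x,y)^2=\sum(x_i-y_i)^2.
\]
Using a basis adapted to $x$ and to $W$, we see that $\deg_x(W)$ is the sum of the weights of the filtration $(W\cap x^s)_s$ of $W$.

Suppose that $y$ has steps $0=Y_0<\dots<Y_h=\R^d$, with weights $\sigma_1>\dots>\sigma_h$. For a function $f$ on subspaces with $f(0)=0$, put
\[
\langle f,y\rangle=\sum_i\sigma_i\big(f(Y_i)-f(Y_{i-1})\big)=\sum_{i<h}(\sigma_i-\sigma_{i+1})f(Y_i)+\sigma_hf(\R^d).
\]
In a common adapted basis one reads off $\langle\deg_x,y\rangle=\langle x,y\rangle$. If $f\leq g$ on the steps of $y$, and if either $f(\R^d)=g(\R^d)$ or $y\geq0$, then $\langle f,y\rangle\leq\langle g,y\rangle$. From the definition,
\begin{equation}\label{degsum}
\deg_x+\deg_y\leq\deg_{x+y}\leq\deg_x+\sqrt d\,|y|,
\end{equation}
and the first inequality is an equality at $\R^d$. Hence, for every filtration $z$,
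\begin{equation}\label{superadd}
\langle x+y,z\rangle\geq\langle x,z\rangle+\langle y,z\rangle.
\end{equation}

Given a flow and $L\in\GL_d(\R)$, let $x_L$ be the filtration that gives weight $-A_i$ to the $i$-th column of $L^{-1}$. Then
\[
\|a_tL\bw\|\asymp\|\bw\|_{x_L,t},\qquad \deg_{x_L}=-\tau_L,\qquad |x_L|=|A|:=\big(\textstyle\sum A_i^2\big)^{1/2}.
\]
Every filtration arises in this way. In particular $\deg_x$ is supermodular, that is, $-\deg_x$ is submodular.

Let $K$ be $\Q$ or $\R$, and let $f$ be a supermodular function on the subspaces of $K^d$, with finitely many values and $f(0)=0$. Define the filtration $z=\HN_K(f)$ by letting $z^s$ be the largest $K$-subspace that maximizes $f-s\dim$. Its steps form the Harder--Narasimhan filtration of $-f$, and its weights are the opposites of the slopes. For a filtration $z$ we put
\[
\pi(z)=\HN_\Q(\deg_z).
\]

\begin{lemma}\label{hn}
Let $f,g$ be two such functions, and let $z=\HN_K(f)$.
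\begin{enumerate}
\item We have $f\leq\deg_z$ on $K$-subspaces, with equality on the steps of $z$. Hence $\langle f,u\rangle\leq\langle z,u\rangle$ for every filtration $u$ defined over $K$, and $\langle f,z\rangle=|z|^2$.
\item If $g-f$ is non-decreasing for inclusion, then $\HN_K(f)\leq\HN_K(g)$.
\item If $x\leq y$, then $\deg_y-\deg_x$ is non-negative and non-decreasing.
\end{enumerate}
In particular $\pi$ preserves the order, and $|\pi(x)|\leq|x|$ for every $x$.
\end{lemma}

\begin{proof}
(1) Let $Z_i$ and $\sigma_i$ be the steps and weights of $z$. Both $Z_{i-1}$ and $Z_i$ maximize $f-\sigma_i\dim$, which gives equality on the steps. For a $K$-subspace $W$, put $W_i=W\cap Z_i$. Then
\[
f(W_i)-f(W_{i-1})\leq f(W_i+Z_{i-1})-f(Z_{i-1})\leq\sigma_i\dim(W_i/W_{i-1}),
\]
and we sum over $i$.

(2) Let $X=\HN_K(f)^s$ and $Y=\HN_K(g)^s$. Then
\[
g(X+Y)-g(Y)\geq f(X+Y)-f(Y)\geq f(X)-f(X\cap Y)\geq s\dim\frac{X+Y}{Y}.
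\]
So $X+Y$ maximizes $g-s\dim$, and $X\subset Y$.

(3) We have $\deg_y(W)-\deg_x(W)=\int_\R\dim\frac{W\cap y^s}{W\cap x^s}\,ds$, and the integrand is non-decreasing in $W$.

Finally $|\pi(x)|^2=\langle x,\pi(x)\rangle\leq|x|\,|\pi(x)|$ by (1).
\end{proof}

We shall use Schmidt's theorem in the following form.

\begin{lemma}\label{schmidtform}
Let $z$ be an algebraic filtration and $\eps>0$. For every non-zero decomposable $\bw\in\wedge^k\Z^d$, representing $W$,
\[
\|\bw\|_{z,t}\gg e^{-t(\deg_{\pi(z)}(W)+\eps)}.
\]
\end{lemma}

\begin{proof}
Write $z=x_L$ for a suitable flow and an algebraic matrix $L$, and put $y=\pi(z)$. Theorem~\ref{point} gives $\|a_tL\bx\|\gg e^{-t(\deg_y(\R\bx)+\eps/d)}$, uniformly in $\bx\in\Z^d\setminus\{0\}$. Choose independent vectors $\bx_1,\dots,\bx_k\in W\cap\Z^d$ whose images realize the successive minima of $a_tL(W\cap\Z^d)$. By Minkowski's second theorem, $\|a_tL\bw\|\gg\prod_j\|a_tL\bx_j\|$. By supermodularity, $\sum_j\deg_y(\R\bx_j)\leq\deg_y(W)$.
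\end{proof}

\subsection{A comparison lemma}\label{comparison}

Fix a flow and a ball $B$ with closure in $U$. Put
\[
\delta=-\tau_M,\qquad S_t(\bw)=\sup_{u\in B}\|a_t\phi(u)\bw\|,\qquad\mathcal X=\{x_L\ ;\ L\in\phi(B)\}.
\]
For $x\in\mathcal X$ we have $\deg_x\geq\delta$, with equality at $\R^d$. We can choose $x$ so that equality holds on any prescribed finite set of subspaces. So for every filtration $u$,
\begin{equation}\label{generic}
\langle\delta,u\rangle=\min_{x\in\mathcal X}\langle x,u\rangle.
\end{equation}
The next lemma bounds $S_t$ from below in terms of a filtration that depends on $M$ only through $\delta$. It requires no arithmetic assumption.

\begin{lemma}\label{compare}
Let $y$ be a filtration, $z=\HN_\R(\delta+\deg_y)$ and $\eps>0$. For every non-zero decomposable $\bw$, representing $W$,
\[
\|\bw\|_{z,t}\ll e^{\eps t}e^{-t\deg_y(W)}S_t(\bw).
\]
\end{lemma}

\begin{proof}
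Let $f=\delta+\deg_y$. Define $u_0=0$ and
\[
u_{n+1}=(u_n+x_n)+y,
\]
where $x_n\in\mathcal X$ is chosen so that $\langle x_n,u_n\rangle=\langle\delta,u_n\rangle$.

We first show that $u_n/n$ tends to $z$. By \eqref{degsum}, $\langle u_n+x_n,y\rangle-\langle u_n,y\rangle$ is bounded independently of $n$. Put $p_n=\langle u_n,z\rangle$. Lemma~\ref{hn}(1) gives, with $C$ independent of $n$,
\[
|u_{n+1}|^2\leq|u_n|^2+2\langle f,u_n\rangle+C\leq|u_n|^2+2p_n+C.
\]
By \eqref{superadd} and \eqref{generic},
\[
p_{n+1}\geq p_n+\langle f,z\rangle=p_n+|z|^2.
\]
So $D_n=|u_n|^2-2np_n+n^2|z|^2$ satisfies
\[
D_{n+1}\leq|u_n|^2-2np_n+(n^2-1)|z|^2+C\leq D_n+C.
\]
As $D_n=n^2\operatorname{dist}(u_n/n,z)^2$, we get $\operatorname{dist}(u_n/n,z)\leq\sqrt{C/n}$. Fix $n\geq1$ with $\sqrt{dC/n}\leq\eps$. Computing in a common adapted basis, we find
\begin{equation}\label{close}
\|\bw\|_{z,t}\ll e^{\eps t}\|\bw\|_{u_n/n,t}.
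\end{equation}

Next let $Q_j(u)=\max\{|w_I|^je^{-tu_I}\ ;\ w_I\neq0\}$, in a basis adapted to $u$. Then $Q_0(0)=1$. For $j\geq1$ we have $Q_j(u)=\|\bw\|_{u/j,t}^j$, so the choice of basis only affects implied constants. Using a basis adapted to $u_j+x_j$ and $y$, and then one adapted to $u_j$ and $x_j$, we obtain
\[
Q_{j+1}(u_{j+1})\ll e^{-t\deg_y(W)}Q_{j+1}(u_j+x_j)\ll e^{-t\deg_y(W)}\|\bw\|_{x_j,t}\,Q_j(u_j).
\]
Since $\|\bw\|_{x_j,t}\ll S_t(\bw)$, these inequalities for $j<n$ give $\|\bw\|_{u_n/n,t}\ll e^{-t\deg_y(W)}S_t(\bw)$. With \eqref{close}, this proves the lemma.
\end{proof}

\subsection{Flows that contract no rational subspace}

The following proposition is the main step. The flow need not be unimodular, and any $d\geq1$ is allowed.

\begin{proposition}\label{core}
Suppose that $\tau_M(R)\geq0$ for every rational subspace $R$, and that $\{W\ ;\ \tau_M(W)\leq c\}$ is definable for every $c<0$. Then for almost every $L\in M$,
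\[
\liminf_{t\to\infty}\tfrac1t\log\lambda_1(a_tL\Z^d)\geq0.
\]
\end{proposition}

\begin{proof}
Take a ball $B$ as in Theorem~\ref{nondiv}, and keep the notation of \S\ref{comparison}. Starting from $y_0=0$, define
\[
\tilde z_{n+1}=\HN_\R(\delta+\deg_{y_n}),\qquad z_{n+1}=\tilde z_{n+1}^{\,+},\qquad y_{n+1}=\pi(z_{n+1}).
\]
By Lemma~\ref{hn}, the map $y_n\mapsto y_{n+1}$ preserves the order. Since $z_1\geq0$ we have $y_1\geq0$, and therefore
\[
0=y_0\leq y_1\leq y_2\leq\cdots.
\]

\noindent\underline{First claim:} $|y_n|\leq\sqrt n\,|A|$.

\smallskip
The filtration $y_n$ is rational and non-negative, and $\delta\leq0$ on rational subspaces. So $\langle\delta,y_n\rangle\leq0$, and by \eqref{generic} there is $x\in\mathcal X$ with $\langle x,y_n\rangle\leq0$. By Lemma~\ref{hn}(1), \eqref{generic} and \eqref{superadd},
\[
|\tilde z_{n+1}|^2=\langle\delta,\tilde z_{n+1}\rangle+\langle y_n,\tilde z_{n+1}\rangle\leq\langle x+y_n,\tilde z_{n+1}\rangle\leq|x+y_n|\,|\tilde z_{n+1}|.
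\]
The claim follows, because
\[
|y_{n+1}|^2\leq|z_{n+1}|^2\leq|\tilde z_{n+1}|^2\leq|x+y_n|^2\leq|y_n|^2+|A|^2.
\]

\noindent\underline{Second claim:} each $z_{n+1}$ is algebraic.

\smallskip
For a filtration $x$, let $P_x(k)$ be the sum of its $k$ largest weights, and interpolate linearly to get a concave function on $[0,d]$. Its corners are at the dimensions of the proper non-zero steps. We always have $\deg_x(W)\leq P_x(\dim W)$. In the dimension of a step, equality holds for that step and for no other subspace.

Write $z=z_{n+1}$ and $y=y_{n+1}$. Each step $Y$ of $y$ satisfies
\[
P_y(\dim Y)=\deg_z(Y)\leq P_z(\dim Y),
\]
so $P_y\leq P_z$ by concavity of $P_z$. Let $W$ be a proper non-zero step of $z$, of dimension $k$. Then $W=\tilde z_{n+1}^{\,s}$ for some $s>0$, and
\[
\deg_{y_n}(W)\leq\deg_y(W)\leq P_y(k)\leq P_z(k)=\delta(W)+\deg_{y_n}(W).
\]
Hence $\delta(W)\geq0$.

If $\delta(W)=0$, then $P_y$ touches $P_z$ from below at the corner $k$, so it has a corner there too. Thus $y$ has a step $Y$ of dimension $k$, and $\deg_z(Y)=P_z(k)$. It follows that $W=Y$ is rational.

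Suppose that $\delta(W)>0$. Consider the set of $k$-dimensional subspaces at which $\delta$ and $\deg_{y_n}$ take the same values as at $W$. It is definable, by our hypothesis and because $y_n$ is rational. All its elements maximize $\delta+\deg_{y_n}-s\dim$, so they are contained in $W$. The set is therefore $\{W\}$, and $W$ is algebraic. This proves the second claim.

\smallskip
Now let $\eps>0$, and let $\bw$ be a non-zero decomposable integer vector, representing a subspace $W$. By the second claim, Lemma~\ref{schmidtform} applies to $z_{n+1}$. Combining it with Lemma~\ref{compare}, we get for each $n$
\[
e^{-t(\deg_{y_{n+1}}(W)+\eps)}\ll\|\bw\|_{z_{n+1},t}\ll\|\bw\|_{\tilde z_{n+1},t}\ll e^{\eps t}e^{-t\deg_{y_n}(W)}S_t(\bw).
\]
Multiply these inequalities for $n=0,\dots,m-1$ and take the $m$-th root. This gives
\[
S_t(\bw)\gg e^{-2\eps t}e^{-t\deg_{y_m}(W)/m}.
\]
By the first claim $\deg_{y_m}(W)\leq\sqrt{dm}\,|A|$, for every $W$. Fixing $m$ large enough, we obtain $c\in(0,1]$ such that $S_t(\bw)\geq ce^{-3\eps t}$ for all $t\geq0$ and all such $\bw$.

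Apply Theorem~\ref{nondiv} with $g=a_t$, $\kappa=ce^{-3\eps t}$ and $\eta=ce^{-4\eps t}$. The set of $u\in B$ with $\lambda_1(a_t\phi(u)\Z^d)<ce^{-4\eps t}$ has measure at most $Ce^{-\alpha\eps t}$. By the Borel--Cantelli lemma, the lower limit along integers $t$ is at least $-4\eps$ almost everywhere on $B$. Between consecutive integers $\lambda_1$ varies by a bounded factor. As $\eps$ is arbitrary and countably many such balls cover $U$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{param}}

We reduce to Proposition~\ref{core} by passing to a quotient, using the same row operations as in \cite[\S1.5]{bs}.

\begin{proposition}\label{quotient}
Suppose that $\Sch^u(M)$ is defined over $\QQ$. Let $(a_t)$ be unimodular, let $s\in\R$, and let $V$ minimize $\tau_M-s\dim$ among rational subspaces. Then for almost every $L\in M$, every $\eps>0$ and all large enough $t$, every $\bx\in\Z^d$ with $\|a_tL\bx\|\leq e^{(s-\eps)t}$ lies in $V$.
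\end{proposition}

\begin{proof}
We may assume that $V\neq\Q^d$ and $A_1\geq\dots\geq A_d$. The ranks $\rho_L([j],V)$ are all maximal on an open subset of $U$ of full measure, and it is enough to work on a ball in this subset. Let $I$ be the set of indices $j$ at which $\rho_M([j],V)$ increases. For $k\notin I$ there are unique coefficients $\alpha_{kj}$, analytic on the ball, such that
\[
\bar L_k=L_k-\sum_{j\in I,\ j<k}\alpha_{kj}L_j
\]
vanishes on $V$. Identify $\Z^d/(V\cap\Z^d)$ with $\Z^{d'}$. The forms $\bar L_k$ are the rows of a matrix $\bar L\in\GL_{d'}(\R)$, and these matrices form a manifold $\bar M$. Let $(\bar a_t)$ be the flow with exponents $A_k-s$, $k\notin I$. Since $A_j\geq A_k$ for $j<k$, the image $\bar\bx$ of $\bx$ in $\Z^{d'}$ satisfies
\begin{equation}\label{bar}
\|\bar a_t\bar L\bar\bx\|\ll_Le^{-st}\|a_tL\bx\|.
\end{equation}

The forms $L_j$, $j\in I$, are independent on $V$, while the $\bar L_k$ vanish on $V$. So for $W\supset V$, the rank $\rho_L([j],W)$ equals $|I\cap[j]|$ plus the rank on $W/V$ of the $\bar L_k$ with $k\leq j$. Hence, for the flow $(\bar a_t)$,
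\[
\tau_{\bar M}(W/V)=\tau_M(W)-s\dim W-c_0,\qquad c_0=\tau_M(V)-s\dim V.
\]
This is non-negative when $W$ is rational. Comparing $V$ with $0$ and with $\Q^d$ gives $c_0\leq\min(0,-sd)$, so $c_0+sk\leq0$ for $0\leq k\leq d$. For $c<0$ and $\dim W=k$, the condition $\tau_{\bar M}(W/V)\leq c$ therefore says that $\tau_M(W)$ is at most the negative number $c+c_0+sk$. By Lemma~\ref{definable} it is definable. So Proposition~\ref{core} applies to $\bar M$, and \eqref{bar} forces $\bar\bx=0$ for large $t$.
\end{proof}

To prove Theorem~\ref{param}, we may multiply $a_t$ by a scalar flow and assume that it is unimodular. The last assertion is then Proposition~\ref{quotient} with $s=s_i$ and $V=V_{i-1}$. It implies that the lower limit of $\frac1t\log\lambda_k$ is at least $s_i$ when $\dim V_{i-1}<k\leq\dim V_i$. These $d$ lower bounds add up to $\tau_M(\R^d)=0$. By Minkowski's second theorem $\frac1t\sum_k\log\lambda_k$ tends to $0$, so each lower bound is a limit.\qed

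\subsection{The subspace theorem}\label{proofmain}

For a unimodular flow with exponents $A=(A_i)$, let $V(A)$ be the smallest rational subspace minimizing $\tau_M$. Either $V(A)=0$, or $\tau_M(V(A))<0$. In both cases $V(A)$ is proper.

\begin{lemma}\label{count}
For any manifold $M$, the union of all the $V(A)$ is contained in a union of at most $d!$ proper rational subspaces.
\end{lemma}

\begin{proof}
For $i=1,\dots,d$, let $K_i$ be the proper subspace of those $\bx\in\Q^d$ with $L_i(\bx)=0$ for all $L\in M$. We show that at most $d!-d$ of the $V(A)$ are contained in no $K_i$.

Let $V=V(A)$ be such a subspace, and list the indices in an order for which $A_i$ is non-increasing. The increments of $\rho_M(\cdot,V)$ along the initial segments form a word in $0$ and $1$. It begins with $1$, as $V$ lies in no $K_i$. Cut the word at each occurrence of $01$, between the two letters. This gives an ordered partition $(B_1,\dots,B_m)$ of $\{1,\dots,d\}$, in which the block $B_j$ carries $p_j$ ones followed by zeros. We have
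\begin{equation}\label{code}
1\leq p_j\leq|B_j|-1\quad(j<m),\qquad 1\leq p_m\leq|B_m|.
\end{equation}
Call $(B_j,p_j)_j$ a \emph{code} of $V$. It does not record the order inside the blocks.

Suppose that $V'=V(A')$ has the same code. Then $\dim V'=\sum p_j=\dim V$. Let $J$ be an initial segment for the order of $A$, consisting of $B_1,\dots,B_{j-1}$ and of $i$ elements of $B_j$. Then
\[
\rho_M(J,V')\leq p_1+\dots+p_{j-1}+\min(i,p_j)=\rho_M(J,V).
\]
By \eqref{ranks}, $\tau_M(V')\leq\tau_M(V)$ for the flow $A$. So $V'\supset V$, and $V'=V$.

The exponential generating function of the codes satisfying \eqref{code} is
\[
\frac{\sum_{n\geq1}nX^n/n!}{1-\sum_{n\geq1}(n-1)X^n/n!}=\frac{Xe^X}{e^X-Xe^X}=\frac X{1-X}.
\]
So there are exactly $d!$ of them. (This is the count of loopless nested matroids, due to Hampe \cite[Theorem~4.5]{hampe}.) The $d$ codes with $m=1$ do not occur, since for them $\tau_M(V)$ would be the sum of the $p_1$ largest $A_i$, which is non-negative.
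\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal V$ be the union given by Lemma~\ref{count}. Almost every $L$ satisfies the conclusion of Proposition~\ref{quotient}, with $s=0$ and $V=V(A)$, for all unimodular flows with $A\in\Q^d$. Fix such an $L$, and suppose that \eqref{total} has infinitely many distinct solutions $\bx_n\notin\mathcal V$. Put $t_n=\log\|\bx_n\|$. Along a subsequence, $t_n^{-1}\log|L_i(\bx_n)|$ converges to some $c_i\in[-\infty,1]$ for each $i$, and $\sum c_i\leq-\eps$. We can thus choose rational numbers $A_i<-c_i$ with sum zero. For this flow, $\|a_{t_n}L\bx_n\|\leq e^{-\eta t_n}$ for some $\eta>0$ and all large $n$ in the subsequence. Hence $\bx_n\in V(A)\subset\mathcal V$ for these $n$, a contradiction.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Curves with an algebraic Schubert closure}\label{curves}

Let $d\geq3$, and let $\nu$ be the nilpotent Jordan block of size $d-1$. Choose $P\in\GL_{d-1}(\Q)$ with all minors non-zero, $g\in\GL_d(\R)$ with algebraic entries, and any $\xi\in\GL_{d-1}(\R)$. Consider the curve
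\[
M=\{\diag(1,Pe^{u\nu}\xi)\,g\ ;\ u\in\R\}.
\]
For every subspace $Z\leq\R^{d-1}$, the limit of $e^{u\nu}\xi Z$ as $u\to\infty$ is $\nu$-invariant, hence a coordinate subspace. So all Pl\"ucker coordinates of $Pe^{u\nu}\xi Z$ are non-zero for large $u$. If $\bw$ is decomposable, then $g\bw=e_1\wedge\bw'+\bw''$, where $\bw'$ and $\bw''$ are decomposable or zero in the exterior algebra of $\langle e_2,\dots,e_d\rangle$. The set of coordinates of $L\bw$ that vanish on all of $M$ is therefore independent of $\xi$, and so is $\Sch(M)$. Taking $\xi=1$ and arguing as in Lemma~\ref{definable}, we see that $\Sch(M)$ is defined over $\QQ$. Thus Theorem~\ref{main} applies for every $\xi$.

The linear span of $M$ consists of the matrices $\diag(q(0),Pq(\nu)\xi)g$, with $q$ a polynomial. If it contains an invertible algebraic matrix, then the entries of $\xi$ generate a field of transcendence degree at most $d-1$. So for generic $\xi$, the Pl\"ucker closure of $M$ has no algebraic point. Moreover, for $A=(1-d,1,\dots,1)$ the real Harder--Narasimhan filtration begins with the line $\R g^{-1}e_1$, which is irrational for suitable $g$.

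\subsection{Many exceptional subspaces}

In this paragraph we prove Theorem~\ref{many}. We construct a large family of rational subspaces, any two of which span the whole space, and in each of which the solutions cannot be covered by finitely many smaller subspaces.

Let $N\geq2$, $b\geq3$, $m=(N+1)b$ and $g=2N-1$. Put $H=\Q^m$, $Y=\Q^g$ and $E=H\oplus Y\oplus Y$. Given two complete flags $F,F'$ of $H$, indexed by dimension, and a linear map $T:H\to Y$, set
\[
P_s=F_{sb+1},\qquad Q_s=F'_{m-sb+1},\qquad C_s=P_s\cap Q_s\qquad(1\leq s\leq N).
\]
Call $(F,F',T)$ \emph{regular} if the $C_s$ are planes in direct sum, and if the kernel of $T$ on $\bigoplus C_s$ is a line, spanned by a vector $\sum\varphi_s$ with $0\neq\varphi_s\in C_s$. In this case put
\[
\Phi=\langle\varphi_1,\dots,\varphi_N\rangle,\qquad \Psi=\Phi\oplus T\Phi\oplus T\Phi\leq E.
\]
We have $\dim\Phi=N$, $\dim T\Phi=N-1$ and $\dim\Psi=3N-2$.

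Let $\mathcal B,\mathcal B'$ be two bases of $H$. Each way of ordering them gives flags $F,F'$. The number of distinct families $(P_s,Q_s)_s$ obtained in this way is
\begin{equation}\label{families}
\Big(\frac{m!}{(b+1)!\,b!^{N-1}(b-1)!}\Big)^2\geq\frac{m!^2}{(b+1)^{2m}}.
\end{equation}

\begin{lemma}\label{transverse}
One can choose $\mathcal B,\mathcal B',T$ so that all the resulting triples are regular, and so that $\Psi\cap\tilde\Psi=0$ for the subspaces attached to any two distinct families.
\end{lemma}

\begin{proof}
Fix two ways of ordering the bases that give distinct families. The requirement that both triples be regular and that $\Psi\cap\tilde\Psi=0$ is Zariski open in $(F,\tilde F,F',\tilde F',T)$, hence in $(\mathcal B,\mathcal B',T)$. It suffices to show that it can be met, since finitely many non-empty open subsets of an affine space have a common rational point.

By symmetry, assume that $P_s\neq\tilde P_s$, and put $j=sb+1$. As the bases vary, $(F,\tilde F)$ and $(F',\tilde F')$ range independently over all pairs of flags in two fixed relative positions. The first position is a permutation that does not preserve $\{1,\dots,j\}$, so it dominates the transposition $(j,j+1)$ in the Bruhat order. The following configuration therefore lies in the closure of ours, and by openness it is enough to check the requirement there. The flag $F$ is given by $(e_1,\dots,e_m)$, the flag $\tilde F$ by the same basis with $e_j+e_{j+1}$ in place of $e_j$, and $F'=\tilde F'$ by $(e_m,\dots,e_1)$. The map $T$ is such that any $g$ of the $Te_i$ are independent.

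Here $C_r=\langle e_{rb},e_{rb+1}\rangle$ for all $r$, and $\tilde C_r=C_r$ except for $\tilde C_s=\langle e_{j-1},e_j+e_{j+1}\rangle$. Let $D=\bigoplus_r(C_r+\tilde C_r)$, a coordinate subspace of dimension $g+2$. Then $\Pi=D\cap\ker T$ is a plane, and a non-zero vector of $\Pi$ has at most one zero among its $g+2$ coordinates. So the hyperplanes $\bigoplus C_r=\{x_{j+1}=0\}$ and $\bigoplus\tilde C_r=\{x_j=x_{j+1}\}$ of $D$ meet $\Pi$ in two distinct lines. For the same reason $\Pi$ projects injectively to each $C_r+\tilde C_r$. Hence the $2N$ vectors $\varphi_r,\tilde\varphi_r$ are independent. Both triples are thus regular, and $\Phi\cap\tilde\Phi=0$. Finally $\dim T(\Phi+\tilde\Phi)=2N-2$, so $T\Phi\cap T\tilde\Phi=0$.
\end{proof}

Fix such a choice. Let $n=m+2g$ and $K=\Q(\sqrt2)\subset\R$, with conjugation $\bx\mapsto\bar\bx$. We identify $K^n$ with $\Q^{2n}$, and regard $E\otimes\R$ as the space of linear forms on $\R^n$. Put
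\[
G_\pm=\{(0,y,\pm\sqrt3\,y)\ ;\ y\in\R^g\},\qquad \hat Q_s=\{(u,Tu,0)\ ;\ u\in Q_s\}.
\]
The matrix $L\in\GL_{2n}(\Q(\sqrt2,\sqrt3))$ has two groups of $n$ rows:
\begin{itemize}
\item the forms $\bx\mapsto\ell(\bx)$, where $\ell$ runs over $\mathcal B$ and the vectors $(0,e_i,\pm\sqrt3\,e_i)$;
\item the forms $\bx\mapsto\ell(\bar\bx)$, where $\ell$ runs over the vectors $(u,Tu,0)$, $u\in\mathcal B'$, and the standard basis of $Y\oplus Y$.
\end{itemize}
To each family $(P_s,Q_s)_s$ we attach a flow. In the first group, the exponent of $\ell$ is $\#\{s\ ;\ \ell\in P_s+G_+\}-N$, increased by $N-1$ if $\ell\in G_+$. In the second group it is $\#\{s\ ;\ \ell\in\hat Q_s\}$. This choice is modeled on the Euler form of quiver representations, as used in \cite{schofield}. Let $W\leq K^n$ be the annihilator of $\Psi$.

\begin{lemma}\label{weights}
For this flow, the sum of the exponents is $1$, every $\Q$-subspace $R$ satisfies $\tau_L(R)\geq0$, and $\tau_L(W)=0$.
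\end{lemma}

\begin{proof}
Multiplication by an element of $K^\times$ rescales each row of $L$, so it preserves $\tau_L$. The smallest minimizer of $\tau_L$ is therefore a $K$-subspace, and we need only consider $K$-subspaces $R$. Let $Z\leq E\otimes\R$ be the annihilator of $R$. It is defined over $K$. All dimensions below are taken over $\R$.

The space $R\otimes_\Q\R$ splits according to the two embeddings of $K$, so the two groups of rows contribute separately to $\tau_L(R)$. Rows of the first group spanning a space $S$ have rank $\dim S-\dim(S\cap Z)$ on $R$. The same holds in the second group, where $S$ is rational. By \eqref{ranks}, applied to each group, $\tau_L(R)=\theta(E)-\theta(Z)$, where
\begin{gather*}
\theta(Z)=(N-1)\dim(Z\cap G_+)+\sum_{s=1}^N\theta_s(Z),\\
\theta_s(Z)=\dim\big(Z\cap(P_s+G_+)\big)+\dim(Z\cap\hat Q_s)-\dim Z.
\end{gather*}
The sum of the exponents is $\tau_L(K^n)=\theta(E)=(N-1)g+N(2-g)=1$. It remains to show that $\theta(Z)\leq1$ and $\theta(\Psi)\geq1$.

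As $G_+$ and $G_-$ are conjugate over $K$, the spaces $Z\cap G_\pm$ have the same dimension $k$. Write $Z\cap G_-=\{(0,y,-\sqrt3\,y)\ ;\ y\in X\}$. Consider the two subspaces
\[
\big(Z\cap(P_s+G_+)\big)\oplus(Z\cap G_-)\qquad\text{and}\qquad Z\cap\hat Q_s
\]
of $Z$. Their intersection has dimension at least $\theta_s(Z)+k$. A vector in it has the form $(u,Tu,0)$ with $u\in C_s$, and its component in $G_-$ shows that $Tu\in X$. Since $T$ has a one-dimensional kernel on $\bigoplus C_s$,
\[
\sum_s\theta_s(Z)+Nk\leq\sum_s\dim(C_s\cap T^{-1}X)\leq k+1.
\]
This says that $\theta(Z)\leq1$.

For $Z=\Psi$ we have $k=N-1$. Also $\varphi_r\in P_s$ for $r\leq s$, and $(\varphi_r,T\varphi_r,0)\in\Psi\cap\hat Q_s$ for $r\geq s$. So
\[
\theta_s(\Psi)\geq(s+N-1)+(N-s+1)-(3N-2)=2-N,
\]
and $\theta(\Psi)\geq(N-1)^2+N(2-N)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Take $b=\lceil\log d\rceil$, and $N$ maximal such that $2n\leq d$. Then $2m=d-O(d/\log d)$, so the number \eqref{families} is at least $d!/(C\log d)^d$.

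Fix a family. By Lemma~\ref{weights} and Theorem~\ref{point}, $\lambda_1(a_tL\Z^{2n})\geq e^{-o(t)}$, while $a_tL(W\cap\Z^{2n})$ has bounded covolume. So all successive minima of this sublattice are $e^{o(t)}$. This remains true if we replace $L$ by $\diag(L,I_{d-2n})$ and $W$ by $W\oplus\Q^{d-2n}$, giving exponent $0$ to the new coordinates. We do so.

Suppose that proper subspaces $V_1,\dots,V_r$ cover all but finitely many solutions, and that none of them contains $W$. Let $\bx_1,\dots,\bx_k\in W\cap\Z^d$ realize the successive minima at time $t$. Any $k$ of the vectors $\sum_ij^i\bx_i$, $1\leq j\leq rk$, span $W$, so one of these vectors lies in no $V_i$. Multiplying it by $\lceil t\rceil$, we get an integer vector $\bx\notin\bigcup V_i$ with $\|\bx\|\geq t$ and $\|a_tL\bx\|\leq e^{o(t)}$. The exponents have sum $1$ and are at least $-N$, so
\[
\prod_i|L_i(\bx)|\leq e^{-t+o(t)},\qquad\|\bx\|\leq e^{Nt+o(t)}.
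\]
As $N<d$, this gives infinitely many solutions with $\eps=1/d$ outside the $V_i$, a contradiction.

Each $W$ is thus contained in some $V_i$. By Lemma~\ref{transverse}, the subspaces $W$ of two distinct families span $\Q^d$. So $r$ is at least the number of families.
\end{proof}

\subsection{Failure of inheritance}

We finally prove Theorem~\ref{noinherit}. By Theorem~\ref{param}, applied to the identity component of $\GL_8(\R)$, there is a lattice $\Delta=L_0\Z^8$ whose successive minima are $e^{o(t)}$ along every unimodular flow with rational exponents.

\begin{lemma}\label{baire}
There are $p,q\in e_1^\perp$, with $e_1,e_2,p,q$ independent, such that the following holds for arbitrarily small $\eta>0$. There are a non-zero decomposable $\bw\in\wedge^2\Delta$ and a number $0<H<2\eta^{-7/8}$ with
\begin{equation}\label{approx}
\|H^{-1}\bw-(e_1+\eta q)\wedge(p+\eta e_2)\|<\eta^2.
\end{equation}
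\end{lemma}

\begin{proof}
For each $j$, the pairs $(p,q)$ for which this holds with some $\eta<1/j$ form an open set. By Baire's theorem it is enough to show that it is dense. Take $p,q\in e_1^\perp$ with $e_1,e_2,p,q$ independent. Let $b_t=\diag(e^{-7t},e^t,\dots,e^t)$ and $\eta=e^{-8t}$. The covering radius of $e^{-t/2}b_t\Delta$ tends to $0$, so this lattice contains vectors tending to $e_1+q$ and to $p$. Their wedge product can be written $c(e_1+q')\wedge p'$, with $p',q'\in e_1^\perp$ and $(c,p',q')\to(1,p,q)$. Its preimage in $\wedge^2\Delta$ is $c\eta^{-7/8}(e_1+\eta q')\wedge p'$. So $(p'-\eta e_2,q')$ belongs to our open set for large $t$.
\end{proof}

Fix such $p,q$, and put $F_0=\langle e_1,e_2\rangle$. Let $n(\alpha,\beta,\gamma)$ be the linear map that sends $e_1$ to $e_1+\alpha p$ and $e_2$ to $e_2+\beta q+\gamma p$, and that is the identity on a fixed complement of $F_0$ containing $p$ and $q$. Let $P$ be the identity component of the stabilizer of $F_0$ in $\GL_8(\R)$. Define
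\[
M'=\{h\,n(\alpha,\beta,\gamma)^{-1}L_0\ ;\ h\in P,\ (\alpha,\beta,\gamma)\in\R^3\},
\]
and let $M\subset M'$ be given by $\alpha>0$ and $\alpha\beta=1$. To a point $L$ of $M'$ we attach the plane
\[
F=L_0L^{-1}F_0=\langle e_1+\alpha p,\ e_2+\beta q+\gamma p\rangle,
\]
which lies in $D=\langle e_1,e_2,p,q\rangle$.

\medskip
\noindent\underline{The Schubert closures agree.} In a grassmannian, the Zariski closure of the $P$-orbit of $Z$ consists of all $Z'$ with $\dim(Z'\cap F_0)\geq\dim(Z\cap F_0)$. Both manifolds are invariant under $P$. So to prove $\rho_M=\rho_{M'}$, it suffices to show that for every subspace $Z$ the minimum of $\dim(Z\cap F)$ is the same over $M$ and over $M'$. We may assume that $0\neq Z\subsetneq D$.

The planes attached to $M$ span $D$ and have no common line. This settles the cases $\dim Z=1$ and $\dim Z=3$. Their Pl\"ucker vectors span
\[
\langle e_1\wedge p,\ e_1\wedge q,\ p\wedge e_2,\ e_1\wedge e_2+p\wedge q\rangle.
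\]
The orthogonal of this space in $\wedge^2D$, for the wedge product, is spanned by $e_1\wedge p$ and $e_1\wedge e_2-p\wedge q$. Its only decomposable elements are the multiples of $e_1\wedge p$. So for a plane $Z\neq\langle e_1,p\rangle$ both minima are $0$, and for $Z=\langle e_1,p\rangle$ both are $1$.

\medskip
\noindent\underline{Few solutions on $M'$.} We use the inheritance principle \cite{k10}, \cite[Theorem~4]{bs}: on a manifold, the almost sure value of $\liminf\frac1t\log\lambda_1(a_tL\Z^d)$ is at least its value at any given point. Since $L_0\in M'$, this lower limit is non-negative for almost every $L\in M'$ and all unimodular flows with rational exponents. The proof of Theorem~\ref{main} in \S\ref{proofmain}, with $\mathcal V=\{0\}$, then shows that \eqref{total} has finitely many solutions.

\medskip
\noindent\underline{Many solutions on $M$.} Let $L\in M$ and $g=LL_0^{-1}$, so that $gF=F_0$. Use the flow with exponents $(-3,-3,1,\dots,1)$. Take $\eta,H,\bw$ as in Lemma~\ref{baire}, and define $t$ by $\eta=e^{-2t}$. Since $\alpha\beta=1$, the vector
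\begin{align*}
v&=(e_1+\eta q)+\alpha(1+\eta\gamma)(p+\eta e_2)\\
&=(e_1+\alpha p)+\eta\alpha(e_2+\beta q+\gamma p)+\eta^2\alpha\gamma e_2
\end{align*}
is within $O(\eta^2)$ of $F$. So $\|a_tgv\|\ll e^{-3t}$. Also $(e_1+\eta q)\wedge(p+\eta e_2)=v\wedge(p+\eta e_2)$, so \eqref{approx} gives
\[
\|a_tg\bw\|\ll H(e^{-3t}e^t+\eta^2e^{2t})\ll e^{-t/4}.
\]
By Minkowski's first theorem there is $\bx\in\Z^8\setminus\{0\}$ with $\|a_tL\bx\|\ll e^{-t/8}$. It satisfies $\prod_i|L_i(\bx)|\ll e^{-t}$ and $\|\bx\|\ll e^{3t}$. As $t$ can be arbitrarily large, the vectors $\lceil t\rceil\bx$ give infinitely many solutions to \eqref{total} with $\eps=1/4$. This proves Theorem~\ref{noinherit}.\qed

\end{document}
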